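\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,vscale=0.74,hscale=0.72]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathfrak H}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\ee}{\mathbf e}
\newcommand{\cF}{\mathcal F}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\new}{\mathrm{new}}

\title[Level mapping class groups in genus one and two]{Malcev Lie algebras of level mapping class groups in genus one and two}
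\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the level $N$ mapping class groups of punctured tori ($N\geq3$) and of the closed surface of genus two are $1$-formal. In genus one, the monodromy of a flat connection gives an explicit quadratic presentation of the Malcev Lie algebra. In genus two we compute the first Betti number for every $N$: it is $0$, $9$, $24$, $54$, $108$ or $153$ according as $\gcd(N,12)$ is $1$, $2$, $3$, $4$, $6$ or $12$. So McCarthy's sufficient condition for its non-vanishing is also necessary. It follows that a finite index subgroup containing the genus two Torelli group has first Betti number at most $153$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Kohno \cite{Ko} used logarithmic flat connections to compute the Malcev Lie algebras of hypersurface complements. For the pure mapping class groups of punctured spheres one finds the completion of a quadratic Lie algebra; a group with this property is called \emph{$1$-formal}. The method was carried over to braid groups of the torus by Calaque, Enriquez and Etingof \cite{CEE}, and to their subgroups defined by torsion points by Calaque and Gonzalez \cite{CG}.

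A mapping class group of positive genus has trivial Malcev Lie algebra, but its subgroups of finite index need not. This paper studies the most classical of them, the level subgroups, in the two genera where the answer can be non-trivial.

We write $\Mod_{g,n}(N)$ for the group of pure mapping classes of a genus $g$ surface with $n$ punctures that act trivially on its first homology modulo $N$, and we omit $n$ when it is zero. The principal congruence subgroups of $\SL_2(\Z)$ and $\Sp_4(\Z)$ are $\Gamma(N)$ and $\Sp(N)$, and $\ee(x)=\exp(2\pi ix)$.

\medskip
\noindent\textbf{Genus at least three.} Hain \cite{Ha} and McCarthy \cite{Mc} proved that, for a closed surface of genus at least three, every finite index subgroup containing the Torelli group has first Betti number $b_1=0$. Its Malcev Lie algebra therefore vanishes.

\medskip
\noindent\textbf{Genus one.} For $N\geq3$ the group $\Mod_{1,1}(N)=\Gamma(N)$ is free. For any number of punctures we show that $\Mod_{1,n}(N)$ is $1$-formal, and we give generators and relations for its Malcev Lie algebra (Theorem \ref{thm:one}). Besides twisted infinitesimal braid relations there are two families of relations, governed by Eisenstein series of weights two and three. The connection that we use is, up to notation, what remains of the one in \cite{CG} when the generators dual to the homology of the torus are set to zero. Matrix-valued connections of this type go back to Etingof \cite{Et}. We prove its flatness directly.

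\medskip
\noindent\textbf{Genus two.} Here the Torelli group is free of infinite rank \cite{Me}, and the vanishing theorem fails. McCarthy \cite{Mc} showed that $b_1(\Mod_2(N))>0$ when $N$ is divisible by $2$ or $3$; see also \cite{Ta}. The value of $b_1$ is classical for $N=2$, follows from the work of Hoffman and Weintraub \cite{HW} for $N=3$, and was found by Kordek and Margalit \cite{KM} for $N=4$. To our knowledge it was not known what happens at the other levels, nor whether $b_1$ is bounded. We obtain the complete answer (Theorem \ref{thm:two}):
\begin{equation}\label{eq:table}
\begin{array}{c|cccccc}
\gcd(N,12)&1&2&3&4&6&12\\ \hline
b_1(\Mod_2(N))&0&9&24&54&108&153
\end{array}
\end{equation}
The Malcev Lie algebra itself is quadratic and depends only on $\gcd(N,12)$. We do not give its relations explicitly.

Equivalently, the Siegel modular functions of arbitrary level with no zero or pole on the locus of Jacobians form, modulo constants, a group of rank $153$. The closest earlier result is due to Cl\'ery and Gritsenko \cite{ClG}, who classified the forms for Hecke-type subgroups of paramodular groups that vanish simply along the diagonal and nowhere else. We allow all congruence subgroups and all multiplicities. As in the theory of Borcherds products \cite{Bo,GN,Br}, we read the divisor of a function on the Fourier--Jacobi coefficients of its logarithm. A function that is new of level $N$ produces a modular form of weight $-1/2$ with poles of order at most $1/4N$. Comparison with $1/\eta$ then forces $N\leq 6$.

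\medskip
\noindent\textbf{Plan of the paper.}
\begin{itemize}
\item Section \ref{sec:conn} constructs the genus one connection and computes its curvature.
\item Section \ref{sec:one} deduces the presentation and the formality in genus one.
\item Section \ref{sec:units} identifies the first cohomology in genus two with a space of divisors, and shows that no new divisor appears at a level $N\geq7$.
\item Section \ref{sec:small} treats the levels $N\leq6$.
\item Section \ref{sec:two} collects the consequences for mapping class groups.
\end{itemize}

\section{A flat connection on moduli spaces of pointed elliptic curves}\label{sec:conn}

\subsection{The moduli spaces}

Fix $N\geq3$ and let $\HH$ be the upper half-plane. Let $\bar X_n$ be the quotient of $\HH\times(\C^n/\C)$, with coordinates $(\tau,z_1,\dots,z_n)$, by the usual action of $(N\Z^2)^n\rtimes\Gamma(N)$. It is a family of abelian varieties over the affine curve $X_1=\Gamma(N)\backslash\HH$. For $i\neq j$ and $\lambda=(m,m')\in(\Z/N)^2$, the equation $z_i-z_j=m\tau+m'$ defines a connected smooth divisor $D_{ij}^\lambda$. Let $X_n$ be the complement of these divisors. The part of $D_{ij}^\lambda$ that meets no other one is a copy of $X_{n-1}$.

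The space $X_n$ is the cover of the orbifold $\mathcal M_{1,n}$ that trivializes $H_1(E,\{z_1,\dots,z_n\};\Z/N)$. This group is dual to the homology of the punctured curve, so $\pi_1(X_n)=\Mod_{1,n}(N)$.

\subsection{Closed one-forms}

Let $\theta$ be the odd Jacobi theta function, and put
\[
K(z,x)=\frac{\theta'(0)\theta(z+x)}{\theta(z)\theta(x)}.
\]
This function is symmetric and $1$-periodic in $z$ and $x$. We need the following classical identities (see \cite{Za,LR}), in which $j=c\tau+d$:
\begin{gather*}
K(z+\tau,x)=\ee(-x)K(z,x),\qquad K\Big(\frac zj,\frac xj\,\Big|\,\frac{a\tau+b}{j}\Big)=j\,\ee\Big(\frac{czx}{j}\Big)K(z,x|\tau),\\
2\pi i\,\partial_\tau K=\partial_z\partial_xK,\qquad K(z,x)K(z,-x)=\wp(z)-\wp(x).
\end{gather*}
Let $x=\xi\tau+\xi'$ run over the non-zero $N$-torsion points, and set
\[
\omega_x=\ee(\xi z)\Big(K(z,x)\,dz+\frac1{2\pi i}\,\partial_xK(z,x)\,d\tau\Big),
\qquad \langle x,\lambda\rangle=\ee(\xi m'-\xi'm).
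\]
The first three identities show that $\omega_x$ is closed and $\Gamma(N)$-invariant, and that the translation $z\mapsto z+m\tau+m'$ multiplies it by $\langle x,\lambda\rangle$. Differentiating the last one in $x$ gives
\begin{equation}\label{eq:wedge}
\omega_x\wedge\omega_{-x}=\frac{\wp'(x)}{2\pi i}\,dz\wedge d\tau .
\end{equation}
The form $\omega_x-dz/z$ is holomorphic along $z=0$. Its restriction there is $(\kappa(\tau)-\wp(x))\,d\tau/2\pi i$, with $\kappa$ independent of $x$.

Substituting $z=z_i-z_j$ gives forms $\omega_{ij}^x=\omega_{ji}^{-x}$ on $X_n$. The forms $\wp(x)d\tau$ are logarithmic on $X_1$, so their span injects into $H^1(X_1;\C)$. As $X_1$ is affine, we can represent a basis of $H^1(X_1;\C)$ by holomorphic forms $\beta_a$ such that
\[
\wp(x)\,d\tau/2\pi i=\sum_ap_{x,a}\,\beta_a\qquad(p_{x,a}\in\C).
\]

\begin{lemma}\label{lem:basis}
The forms $\beta_a$ and $\omega_{ij}^x$ ($i<j$) give a basis of $H^1(X_n;\C)$.
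\end{lemma}

\begin{proof}
The kernel of the residue map on $H^1(X_n)$ is $H^1(\bar X_n)$. This equals $H^1(X_1)$, because $\Gamma(N)$ has no invariants in the first cohomology of a fiber. On a fiber, the class of $D_{ij}^\lambda$ does not depend on $\lambda$, and the classes of different pairs $i<j$ are linearly independent. So for each pair the residues of a class sum to zero over $\lambda$. The residues $\langle x,\lambda\rangle$ of the $\omega_{ij}^x$ are the non-trivial characters of $(\Z/N)^2$, which form a basis of the functions with zero sum.
\end{proof}

\subsection{The Lie algebra and the connection}

\begin{definition}
The graded complex Lie algebra $\g_n(N)$ has generators $u_a$ and $t_{ij}^x=t_{ji}^{-x}$ in degree one. Put
\[
t_{ij}(\lambda)=\sum_x\langle x,\lambda\rangle t_{ij}^x,\qquad
E_{ij}(\tau)=\sum_x\wp'(x|\tau)\,[t_{ij}^x,t_{ij}^{-x}].
\]
The relations are the following, for distinct $i,j,k,l$ and all $\lambda,x,a,\tau$:
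\begin{gather}
[t_{ij}(\lambda),t_{kl}^x]=0,\tag{R1}\\
[t_{ij}(\lambda),\langle x,\lambda\rangle t_{ik}^x+t_{jk}^x]=0,\tag{R2}\\
\Big[t_{ij}(\lambda),\,u_a-\sum_xp_{x,a}\langle x,\lambda\rangle t_{ij}^x\Big]=0,\tag{R3}\\
\sum_{j:\,j\neq i}E_{ij}(\tau)=0.\tag{R4}
\end{gather}
\end{definition}

Given elements $u_a$ and $t_{ij}^x=t_{ji}^{-x}$ of any Lie algebra, consider the closed form
\[
\Omega=\sum_a\beta_a\,u_a+\sum_{i<j}\sum_x\omega_{ij}^x\,t_{ij}^x .
\]

\begin{proposition}\label{prop:curv}
The residues of $[\Omega,\Omega]$ along all the $D_{ij}^\lambda$ vanish in $H^1(X_{n-1})$ if and only if \textup{(R1)--(R3)} hold. In that case
\begin{equation}\label{eq:curv}
[\Omega,\Omega]=\frac1{2\pi i}\sum_i\Big(\sum_{j:\,j\neq i}E_{ij}(\tau)\Big)dz_i\wedge d\tau .
\end{equation}
\end{proposition}

\begin{proof}
The residue along $D_{ij}^\lambda$ is $2[t_{ij}(\lambda),\Omega']$, where
\[
\Omega'=\sum_a\beta_a\Big(u_a-\sum_xp_{x,a}\langle x,\lambda\rangle t_{ij}^x\Big)
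+\sum_{k,x}\omega_{jk}^x\big(\langle x,\lambda\rangle t_{ik}^x+t_{jk}^x\big)+\sum_{k<l,\;x}\omega_{kl}^x\,t_{kl}^x
\]
and $k,l\notin\{i,j\}$. We have dropped the term in $\kappa$, which is a multiple of $t_{ij}(\lambda)$. Lemma \ref{lem:basis} for $X_{n-1}$ gives the first assertion.

If (R1)--(R3) hold, the residues vanish as forms, so $[\Omega,\Omega]$ is holomorphic on $\bar X_n$. In a holomorphic two-form on $\bar X_n$, the coefficients of the $d(z_i-z_n)\wedge d(z_j-z_n)$ depend only on $\tau$, and the other coefficients are affine in $z$. The translation group $(\Z^2)^n$ thus acts unipotently on these forms. It also acts through a finite quotient, so it acts trivially. Hence $[\Omega,\Omega]$ equals its average under translations. The only products that survive averaging are the $\omega_{ij}^x\wedge\omega_{ij}^{-x}$. Now use \eqref{eq:wedge} and $E_{ji}=-E_{ij}$.
\end{proof}

In particular, $d-\Omega$ is a flat connection on $X_n$ with values in $\g_n(N)$.

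\section{Formality in genus one}\label{sec:one}

\subsection{The holonomy Lie algebra}

Let $\h$ be the holonomy Lie algebra of $X_n$. It is the quotient of the free Lie algebra on $H_1(X_n;\C)$ by the ideal generated by the image of $H_2(X_n;\C)\to\Lambda^2H_1(X_n;\C)$. Take for $u_a,t_{ij}^x\in\h$ the basis dual to that of Lemma \ref{lem:basis}. By construction, the $\h$-valued form $[\Omega,\Omega]$ is exact.

\begin{lemma}\label{lem:hol}
The relations \textup{(R1)--(R4)} hold in $\h$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:curv} gives (R1)--(R3) and \eqref{eq:curv}. Fix $\tau$ and points $z_k$ with distinct imaginary parts in $(0,\operatorname{Im}\tau)$. Translating $\tau$ and $z_i$ independently by $[0,N]$ describes a two-torus in $X_n$. The integral of \eqref{eq:curv} over this torus is a non-zero multiple of the constant term of $\sum_jE_{ij}$ at infinity. So this constant term vanishes. The images of these tori under $\SL_2(\Z)$ give the same conclusion at every cusp. The $\wp'(x)$ are Eisenstein series of weight three, and a cuspidal combination of Eisenstein series is zero. This proves (R4).
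\end{proof}

\subsection{The monodromy morphism}

\begin{theorem}\label{thm:one}
For $N\geq3$ and $n\geq1$, the monodromy of $d-\Omega$ identifies the complex Malcev Lie algebra of $\Mod_{1,n}(N)$ with the degree completion of $\g_n(N)$. In particular $\Mod_{1,n}(N)$ is $1$-formal.
\end{theorem}

\begin{proof}
We argue as in \cite{CEE,CG}. Let $\m$ be the Malcev Lie algebra. The monodromy gives a filtered morphism $\m\to\hat\g_n(N)$, which is given in degree one by the periods of $\Omega$. Lemma \ref{lem:hol} and the canonical surjection $\h\to\gr\m$ yield
\[
\g_n(N)\twoheadrightarrow\h\twoheadrightarrow\gr\m\longrightarrow\g_n(N).
\]
The composite is the identity on generators. So all three maps are bijective, and so is $\m\to\hat\g_n(N)$.
\end{proof}

\section{Units on moduli spaces of genus two curves}\label{sec:units}

\subsection{Humbert surfaces}

Write a point of the Siegel space $\HH_2$ as $Z=\left(\begin{smallmatrix}\tau&z\\ z&\tau'\end{smallmatrix}\right)$, and put $Y=\operatorname{Im}Z$. For $v=(a,b,c,d,e)$ in $V=\Z^5$, set
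\[
\ell_v(Z)=a\tau+bz+c\tau'+d(z^2-\tau\tau')+e,\qquad \Delta(v)=b^2-4ac-4de .
\]
We recall some classical facts; see \cite[Chapter IX]{vdG}. The rule $\ell_{vg}(Z)=\det(CZ+D)\,\ell_v(gZ)$, where $(C\ D)$ is the lower half of $g$, defines a right action of $\Sp_4(\Z)$ on $V$ that preserves $\Delta$. One may identify $V$ with the lattice of traceless endomorphisms of $\Z^4$ that are self-adjoint for the symplectic form and scalar modulo $2$. Then $v^2=\Delta(v)$, and the endomorphisms divisible by $2$ form the sublattice $L=\{b\text{ even}\}$.

The map $v\mapsto(1+v)/2$ identifies $Q=\{v:\Delta(v)=1\}$ with the set of ordered splittings of $\Z^4$ into two orthogonal symplectic planes. So $Q$ is a single orbit, with stabilizer $\SL_2(\Z)^2$. The locus of products of elliptic curves is the union $H$ of the surfaces $H(v)=\{\ell_v=0\}$, $v\in Q$. Its complement is the quotient of Teichm\"uller space by the Torelli group \cite{Me}.

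A \emph{unit of level $N$} is an $\Sp(N)$-invariant meromorphic function $F$ on $\HH_2$ with no zero or pole outside $H$. Its \emph{divisor} is the even function $\mu(v)=\operatorname{ord}_{H(v)}F$ on $Q$. The divisor of $F\circ g$ is the function $\mu^g$ defined by $\mu^g(vg)=\mu(v)$. Let $R(N)$ be the space of functions $Q/\Sp(N)\to\Q$, and let $U(N)\subset R(N)$ be spanned by the divisors of units of level $N$. Taking norms shows that $U(N)^{\Sp(M)}=U(M)$ when $M\mid N$.

\begin{proposition}\label{prop:H1}
Residues give an isomorphism $H^1(\Mod_2(N);\Q)\simeq U(N)$. For $N\geq3$ the group $\Mod_2(N)$ is $1$-formal.
\end{proposition}

\begin{proof}
By taking invariants we may assume that $N\geq3$. Then $X=\Sp(N)\backslash(\HH_2-H)$ is a smooth variety with fundamental group $\Mod_2(N)$. Finite index subgroups of $\Sp_4(\Z)$ have finite abelianization \cite{BMS}, so $\Sp(N)\backslash\HH_2$ has $b_1=0$. Hence the residue map along $H$ is injective on $H^1(X;\Q)$. Also, a smooth compactification of $X$ has $b_1=0$. So $H^1(X;\Q)$ is spanned by the classes $d\log F/2\pi i$ of invertible regular functions, and $W_1H^1(X)=0$. The last condition implies $1$-formality, by Morgan's theorem \cite{Mo}; see also \cite{DPS}.
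\end{proof}

\subsection{Fourier expansions}

Let $F$ be a unit of level $N$ with divisor $\mu$. For $T=(n,r,s)$ write $T\cdot Z=n\tau+rz+s\tau'$.

If $v\in Q$ and $d\neq0$, then $d\cdot\ell_v(Z)=-\det(d\cdot Z+B)-1/4$ for a real symmetric matrix $B$. Since $|\det(d\cdot Z+B)|\geq d^2\det Y$, the surface $H(v)$ lies in $\det Y\leq1/4$. Over the convex set $\mathcal R=\{Y>0:\det Y>1/4\}$, the zeros and poles of $F$ therefore lie on the hyperplanes $w\cdot Z+e=0$, where $w=(a,b,c)$ and $b^2-4ac=1$. The \emph{walls} $w\cdot Y=0$ form a locally finite family and cut $\mathcal R$ into \emph{chambers}. Over a chamber $C$ the closed form $d\log F$ has a Fourier expansion
\[
d\log F=(\text{constant form})+\sum_{0\neq T\in\frac1N\Z^3}\lambda_C(T)\;d\,\ee(T\cdot Z).
\]
For $t\in\frac1N\Z$ put
\[
\hat\mu_w(t)=\frac1N\sum_{e\bmod N}\mu(a,b,c,0,e)\,\ee(te).
\]

\begin{lemma}\label{lem:koecher}
Suppose that $T\cdot Y<0$ for some $Y>0$. If $T=tw$, where $w$ defines a wall, $t>0$ and $w\cdot Y>0$ on $C$, then $\lambda_C(T)=-\hat\mu_w(t)/t$. In all other cases $\lambda_C(T)=0$.
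\end{lemma}

\begin{proof}
Over a neighborhood of a general point of the wall $w\cdot Y=0$, the function $F$ is the product of an invertible holomorphic function and
\[
P=\prod_{e\bmod N}\big(1-\ee((w\cdot Z+e)/N)\big)^{\mu(a,b,c,0,e)} .
\]
For $w\cdot Y>0$ we have $\log P=-\sum_{t>0}t^{-1}\hat\mu_w(t)\,\ee(tw\cdot Z)$. For $w\cdot Y<0$, only the indices $tw$ with $t\leq0$ occur in $d\log P$. So $\lambda_C(T)$ can change only across a wall proportional to $T$. If $T=tw$ with $t>0$, it changes by $-\hat\mu_w(t)/t$ on passing to the positive side.

In particular $\lambda_C(T)$ takes a single value $\lambda^-$ on the chambers that meet $\{T\cdot Y<0\}$. It remains to show that $\lambda^-=0$, which is Koecher's argument. Choose $y\in\Z^2$ with $T\cdot(yy^t)<0$, and a non-zero $y'\in\Z^2$ orthogonal to $y$. The function $F$ is invariant under $Z\mapsto U_kZU_k^t$, where $U_k=1+kNy\,(y')^t$. Fix $Y_0$ in a chamber. Then $T\cdot(U_kY_0U_k^t)\to-\infty$ as $k\to\infty$. For large $k$ the expansion at $Y_0$ thus contains terms with coefficient $\lambda^-$ whose exponential factor is unbounded. Convergence forces $\lambda^-=0$.
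\end{proof}

\subsection{Fourier--Jacobi coefficients}

For a wall with $c\geq1$, completing the square gives
\[
w\cdot Y\geq c\det Y/Y_{11}-Y_{11}/4c .
\]
So the region $\det Y>\max(1,Y_{11}^2)/4$ lies on the positive side of all these walls. The surfaces $H(v)$ that meet it have $c=d=0$, and their equations do not involve $\tau'$. Hence $\partial_{\tau'}\log F$ is holomorphic there, and
\[
\frac1{2\pi i}\,\partial_{\tau'}\log F=\sum_{s\in\frac1N\Z}\psi_s^F(\tau,z)\,\ee(s\tau')
\]
with $\psi^F_s$ holomorphic on $\HH\times\C$.

An element $g$ of the Jacobi subgroup of $\Sp_4(\Z)$ acts in the usual way on $(\tau,z)$, and adds a function of $(\tau,z)$ to $\tau'$. It commutes with $\partial_{\tau'}$, so
\begin{equation}\label{eq:slash}
\psi_s^{F\circ g}=\psi_s^F|g
\end{equation}
for the slash action of weight $0$ and index $s$. Thus $\psi_s^F$ transforms as a Jacobi form for $(N\Z)^2\rtimes\Gamma(N)$.

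Now take $s=1/N$. The function $\psi^F_{1/N}(\tau,Nz)$ has index $N$ for the lattice $\Z^2$. It has a theta decomposition \cite[\S5]{EZ}
\[
\psi_{1/N}^F(\tau,Nz)=\sum_{b\bmod2N}h^F_b(\tau)\,\theta_{N,b}(\tau,z),\qquad
\theta_{N,b}=\sum_{k\equiv b\ (2N)}q^{k^2/4N}\ee(kz),
\]
where $q=\ee(\tau)$. We call $h^F=(h_b^F)$ the \emph{theta vector} of $F$. Recall that
\begin{equation}\label{eq:thetaS}
\theta_{N,b}\Big({-\frac1\tau},\frac z\tau\Big)=\sqrt{\frac{\tau}{2Ni}}\;\ee\Big(\frac{Nz^2}\tau\Big)\sum_{b'\bmod 2N}\ee\Big({-\frac{bb'}{2N}}\Big)\theta_{N,b'}(\tau,z).
\end{equation}
So $h^F$ transforms with weight $-1/2$ under a unitary representation. Its Fourier coefficient of exponent $(4a-b^2)/4N$ is $\lambda_C(T)/N$, where $T=(a,b,1)/N$ and $C$ is any chamber that meets the region above. By Lemma \ref{lem:koecher},
\begin{equation}\label{eq:polar}
h_b^F=\begin{cases}-\hat\mu_{((b^2-1)/4,\,b,\,1)}(1/N)\;q^{-1/4N}+O(1)&\text{if $b$ is odd,}\\ O(1)&\text{if $b$ is even.}\end{cases}
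\end{equation}

\begin{proposition}\label{prop:eta}
If $N\geq7$, then $h^F=0$. If $N=6$, then $\eta\,h^F$ is constant, where $\eta$ is Dedekind's function.
\end{proposition}

\begin{proof}
Put $f_F=\sum_b|\eta h_b^F|^2$. By \eqref{eq:slash} and unitarity, $f_F\circ\gamma=f_{F\circ\gamma}$ for $\gamma\in\SL_2(\Z)$. So $f_F$ is a subharmonic function on $\Gamma(N)\backslash\HH$. Each $F\circ\gamma$ is again a unit of level $N$, so \eqref{eq:polar} shows that $f_F=O(|q|^{1/12-1/2N})$ at every cusp. For $N\geq7$ it tends to zero at the cusps, hence vanishes. For $N=6$ it is bounded, hence constant. Its Laplacian is a positive multiple of $\sum_b|(\eta h_b^F)'|^2$, so each $\eta h_b^F$ is then constant.
\end{proof}

\subsection{New divisors}

Let $R^\new(N)\subset R(N)$ consist of the functions whose average over $\Sp(N/p)/\Sp(N)$ vanishes for every prime $p\mid N$. Put $U^\new(N)=U(N)\cap R^\new(N)$. The averaging operators commute and preserve $U(N)$, so
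\begin{equation}\label{eq:new}
U(N)=\bigoplus_{M\mid N}U^\new(M).
\end{equation}

\begin{lemma}\label{lem:detect}
Let $\mu\in R^\new(N)$. If $\sum_{e\bmod N}\mu^g(0,1,1,0,e)\,\ee(e/N)=0$ for all $g\in\Sp_4(\Z)$, then $\mu=0$.
\end{lemma}

\begin{proof}
Let $v_0=(0,1,1,0,0)$, and let $\sigma$ be the translation $\tau'\mapsto\tau'+1$, so that $v_0\sigma^e=(0,1,1,0,e)$. Let $\Z^4=P_1\oplus P_2$ be the splitting given by $v_0$. The substitution $Z\mapsto UZU^t$ with $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ takes $H(v_0)$ to $z=0$, and takes $\sigma$ to the translation by $\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$. So $\sigma$ is the transvection along $x_1+x_2$, with $x_i$ primitive in $P_i$.

Regard $\mu$ as the function $g\mapsto\mu(v_0g)$ on $\Sp_4(\Z/N)$. As $\mu$ is rational, the hypothesis holds with any primitive character of $\Z/N$ in place of $\ee(e/N)$. For $p^j\,\|\,N$, let $B_p$ be the operator on functions on $\Sp_4(\Z/p^j)$ that subtracts the left average over $\langle\sigma^{p^{j-1}}\rangle$. The hypothesis then reads $(\bigotimes_pB_p)\mu=0$. Since $R^\new(N)=\bigotimes_pR^\new(p^j)$, it is enough to show that $B_p$ is injective on $R^\new(p^j)$.

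A function in the kernel is left invariant under the group $G$ generated by $\SL_2(\Z/p^j)^2$ and $\sigma^{p^{j-1}}$. The $p^{j-1}$-th power of the transvection along a vector $x$ depends only on $x$ modulo $p$. It lies in $\SL_2(\Z/p^j)^2$ if one component of $x$ vanishes modulo $p$. Otherwise it is conjugate to $\sigma^{p^{j-1}}$ under this subgroup. So $G$ contains all these powers. They generate the kernel of reduction modulo $p^{j-1}$. Indeed, for $j=1$ transvections generate $\Sp_4(\FF_p)$, and for $j\geq2$ the matrices $xx^t$ span the symmetric matrices over $\FF_p$. This kernel is normal, so the function is also right invariant under it. Being new, the function is zero.
\end{proof}

A non-zero element of $U^\new(N)$ has a multiple that is the divisor of a unit $F$. By Lemma \ref{lem:detect} and \eqref{eq:polar}, some translate of $F$ has a non-zero theta vector. Together with Proposition \ref{prop:eta}, this gives:

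\begin{theorem}\label{thm:seven}
$U^\new(N)=0$ for $N\geq7$.\qed
\end{theorem}

\section{Units of small level}\label{sec:small}

\subsection{Levels at most four}

\begin{proposition}\label{prop:low}
For $N=1,2,3,4$, the space $U^\new(N)$ has dimension $0,9,24,45$ respectively.
\end{proposition}

\begin{proof}
The group $\Mod_2$ has finite abelianization. The quotient of $\Mod_2(2)$ by the hyperelliptic involution is $\pi_1(\mathcal M_{0,6})$, for which $b_1=9$. Kordek and Margalit \cite{KM} prove that $b_1(\Mod_2(4))=54$.

For $N=3$ we use two facts from \cite{HW}. First, $H^2(\Sp(3);\Q)$ has dimension $21$. Second, the Igusa compactification of level three is the blow-up of the Burkhardt quartic at its $45$ nodes; the exceptional divisors are the Humbert surfaces, and the boundary lies over $40$ planes. The Gysin sequence and the first fact give $\dim U(3)\geq45-21=24$. By the second, a unit is determined up to a constant by its orders along the planes, so $\dim U(3)\leq40$. The permutation module of $\Sp_4(\FF_3)$ on the $45$ surfaces has irreducible constituents of dimensions $1$, $20$ and $24$. The trivial one does not lie in $U(3)$, because $U(1)=0$. Hence $\dim U(3)=24$.
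\end{proof}

\subsection{Level five}

\begin{proposition}\label{prop:five}
$U^\new(5)=0$.
\end{proposition}

\begin{proof}
As above, it is enough to show that $h^F=0$ for every unit $F$ of level five. Write $b=5\epsilon+2y$ with $\epsilon\in\Z/2$ and $y\in\Z/5$. Then
\[
\ee(b^2/20)=\ee(\epsilon^2/4)\,\ee(y^2/5),\qquad \ee(-bb'/10)=(-1)^{\epsilon\epsilon'}\ee(-2yy'/5).
\]
So the transformation law of $(\theta_{5,b})$ is the tensor product of that of $(\theta_{1,\epsilon})$ with the Weil representation of $\SL_2(\FF_5)$. Each function
\[
\phi_y=h^F_{2y}\,\theta_{1,0}+h^F_{5+2y}\,\theta_{1,1}
\]
therefore transforms as a Jacobi form of weight $0$ and index $1$ for $\Gamma(5)$. Its transform by $\gamma\in\SL_2(\Z)$ is a linear combination of the corresponding functions for $F\circ\gamma$. We have $\theta_{1,0}=1+O(q)$ and $\theta_{1,1}=O(q^{1/4})$. So \eqref{eq:polar} shows that at every cusp $\phi_y$ has a limit, and that this limit does not depend on $z$.

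For each $\tau$, the weak Jacobi forms
\[
\phi_{0,1}=\zeta+10+\zeta^{-1}+O(q),\qquad\phi_{-2,1}=\zeta-2+\zeta^{-1}+O(q)\qquad(\zeta=\ee(z))
\]
of \cite[\S9]{EZ} form a basis of the theta functions of index one. Write $\phi_y=f_0(\tau)\phi_{0,1}+f_2(\tau)\phi_{-2,1}$. Then $f_0$ and $f_2$ are holomorphic modular forms for $\Gamma(5)$ of weights $0$ and $2$. So $f_0$ is constant, and $f_2$ has constant term $-f_0$ at every cusp. The residue theorem for $f_2\,d\tau$ gives $f_0=0$. Thus $f_2$ is a cusp form. It vanishes because the modular curve of level five has genus zero.
\end{proof}

\subsection{Level six: a finite Fourier transform}

Let $(v,v')=bb'/2-ac'-ca'-de'-ed'$ be the bilinear form of $\Delta/4$. On the group $D=V/6L$, of order $12\cdot6^4$, define the unitary operator
\[
\cF\mu(v')=|D|^{-1/2}\sum_{v\in D}\ee\big((v,v')/6\big)\,\mu(v).
\]
It commutes with $\Sp_4(\Z)$. Let $S=\{v\in D:\Delta(v)\equiv1\bmod24\}$, and let $\Pi$ be multiplication by the indicator function of $S$. The primary decomposition of $D$ gives $\cF=\cF_2\otimes\cF_3$ and $S=S_2\times S_3$, where
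\[
S_2=\{b=\pm1\bmod 4\}\times\{(a,c,d,e)\in\FF_2^4:ac+de=0\},\qquad S_3=\{v\in\FF_3^5:\Delta(v)=1\}.
\]
These sets have $20$ and $90$ elements.

Two elements of $Q$ agree modulo $6L$ exactly when their splittings agree modulo $6$. So $Q/\Sp(6)$ injects into $S$. It has $|\Sp_4(\Z/6)|/|\SL_2(\Z/6)|^2=20\cdot90$ elements, hence equals $S$. We regard the elements of $R(6)$ as functions on $D$ supported on $S$.

\begin{lemma}\label{lem:75}
The operator $\Pi\cF$ preserves the even part of $R(6)$. The space $\mathcal E=\{\mu\in R(6):\cF\mu=\mu\}$ has dimension $75$ and lies in $R^\new(6)$.
\end{lemma}

\begin{proof}
Elements of $\mathcal E$ are even, because $\cF^2\mu(v)=\mu(-v)$. By unitarity, $\cF\mu=\mu$ is equivalent to $\Pi\cF\mu=\mu$. An even function on $S_2\times S_3$ is the sum of a function that is even in each variable and one that is odd in each variable.

On $S_2$ the kernel of $\cF_2$ is $\frac18(-i)^{bb'}(-1)^{B(u,u')}$, where $u=(a,c,d,e)$ and $B$ is the polar form of $q_0=ac+de$. So the compression of $\cF_2$ to $S_2$ kills even functions. On odd functions it is $-\frac i4C_2$, where $C_2$ is the $10\times10$ matrix $((-1)^{B(u,u')})$. We have
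\[
C_2^2(u,u')=\sum_{y\in\FF_2^4}\frac{1+(-1)^{q_0(y)}}2\,(-1)^{B(u+u',y)}=8\,\delta_{u,u'}+2(-1)^{q_0(u+u')},
\]
that is, $C_2^2=8+2C_2$. As $C_2$ has trace $10$, its eigenvalues are $4$ and $-2$, each with multiplicity $5$.

The kernel of $\cF_3$ is $3^{-5/2}\ee(\Delta(v,v')/3)$, where $\Delta(\cdot,\cdot)$ is the symmetric bilinear form with $\Delta(v,v)=\Delta(v)$. Its compression to odd functions on $S_3$ is $J=\frac i9C_3$, where $C_3$ is the $45\times45$ matrix of the Legendre symbols of the $\Delta(v,v')$. To compute $J^2$, write the indicator function of $S_3$ as $\frac13\sum_{k\bmod 3}\ee(k(\Delta-1)/3)$. The term $k=0$ contributes $\frac13\cF_3^2=-\frac13$. For $k=\pm1$ and $v,v'\in S_3$, completing the square gives
\[
\sum_{y\in\FF_3^5}\ee\Big(\frac{\Delta(v+v',y)+k(\Delta(y)-1)}3\Big)=k\,i\,3^{5/2}\,\ee\Big(\frac{k\Delta(v,v')}3\Big),
\]
so each of these two terms contributes $\frac i3J$. Thus $J^2=(-1+2iJ)/3$, that is, $C_3^2=27+6C_3$. As $C_3$ has trace $45$, its eigenvalues are $9$ and $-3$, with multiplicities $15$ and $30$.

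Hence $\Pi\cF$ is zero on the functions that are even in each variable, and is the rational operator $C_2\otimes C_3/36$ on those that are odd in each variable. Its fixed space has dimension $5\cdot15$. A function that is odd in each variable has zero average over each factor, so it is new.
\end{proof}

\subsection{Level six: the units}

\begin{proposition}\label{prop:six}
$U^\new(6)=\mathcal E$.
\end{proposition}

\begin{proof}
We first construct the units. Let $M$ be the lattice $6L$ with the quadratic form $-\Delta/24$. It is even of signature $(2,3)$, with dual lattice $V$ and discriminant group $D$. In its Weil representation, the two standard generators act as multiplication by $\ee(-\Delta/24)$ and as $\ee(1/8)\cF$.

Borcherds' theorem \cite[Theorem 13.3]{Bo} says the following for this lattice. Let $f$ be a weakly holomorphic modular form of weight $-1/2$ for this representation, with Fourier coefficients $c(v,n)$ that are integers for $n\leq0$. Then there is a meromorphic form on $\HH_2$ of weight $c(0,0)/2$, with a unitary character, for the group of isometries of $M$ fixing $f$. Its zeros and poles lie on the surfaces $\ell_v=0$ with $v\in V$ primitive and $\Delta(v)>0$, and have order $\sum_{k\geq1}c(kv,-k^2\Delta(v)/24)$.

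Let $\mu\in\mathcal E$ be integer-valued. The transformation law of $\eta$ shows that $f=\mu/\eta$ is such a form. Its principal part is $\mu\,q^{-1/24}$ and it has no constant term. The resulting function has weight zero and divisor $\mu$. It is automorphic for $\Sp(12)$, with a character of finite order \cite{BMS}. So $\mu\in U(12)^{\Sp(6)}=U(6)$.

Conversely, let $\mu\in U^\new(6)$ be the divisor of a unit $F$. For any function $\nu$ on $D$ and $b\in\Z/12$, put
\[
A\nu(b)=\sum_{a,e\bmod6}\nu(a,b,1,0,e)\,\ee(e/6).
\]
By Proposition \ref{prop:eta} and \eqref{eq:polar}, $h_b^F=-A\mu(b)/6\eta$. Let $\gamma$ be the transformation $(\tau,z,\tau')\mapsto(-1/\tau,z/\tau,\tau'-z^2/\tau)$. Then \eqref{eq:slash} and \eqref{eq:thetaS} give
\begin{equation}\label{eq:A1}
A(\mu^\gamma)(b')=12^{-1/2}\sum_b\ee(-bb'/12)\,A\mu(b).
\end{equation}
On the other hand $(a,b,c,d,e)\gamma=(e,b,d,-c,-a)$, so that
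\[
A(\mu^\gamma)(b)=\sum_{a,e}\mu(a,b,0,1,e)\,\ee(-a/6).
\]
In the expression for $A(\cF\mu)(b')$, the sums over $a'$ and $e'$ force $c=0$ and $d=1$. This leaves
\begin{equation}\label{eq:A2}
A(\cF\mu)(b')=12^{-1/2}\sum_b\ee(bb'/12)\,A(\mu^\gamma)(b).
\end{equation}
By \eqref{eq:A1}, \eqref{eq:A2} and Fourier inversion, $A(\cF\mu-\mu)=0$. The same holds for every translate of $\mu$. So $\cF\mu-\mu$ lies in
\[
W=\{\nu:A(\nu^g)=0\text{ for all }g\in\Sp_4(\Z)\}.
\]

Let $\delta$ be the translation $\tau\mapsto\tau+1$, so that $(a,b,c,d,e)\delta=(a,b,c-d,d,e+a)$. Then
\[
A\big(\ee(-\Delta/24)\,\nu\big)(b)=\ee(-b^2/24)\,A(\nu^\delta)(b).
\]
Thus $W$ is stable under multiplication by $\ee(-\Delta/24)$. It is then stable under $\Pi$, which is a polynomial in this operator. Therefore $\Pi\cF\mu-\mu\in W$. This function is rational by Lemma \ref{lem:75}, and it is new because $\Pi\cF$ commutes with $\Sp_4(\Z)$. It vanishes by Lemma \ref{lem:detect}, whose hypothesis is the case $b=1$ of the condition defining $W$. Hence $\mu\in\mathcal E$.
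\end{proof}

\section{Malcev Lie algebras in genus two}\label{sec:two}

\begin{theorem}\label{thm:two}
Let $N\geq1$ and $N_0=\gcd(N,12)$.
\begin{enumerate}
\item The first Betti number of $\Mod_2(N)$ is given by \eqref{eq:table}. In particular it vanishes if and only if $N$ is prime to $6$.
\item The inclusion $\Mod_2(N)\subset\Mod_2(N_0)$ induces an isomorphism of Malcev Lie algebras, and $\Mod_2(N)$ is $1$-formal.
\item Let $G\subset\Mod_2$ be a subgroup of finite index containing the Torelli group. Then $H^1(G;\Q)\simeq U(12)^G$. In particular $b_1(G)\leq153$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:seven} and Section \ref{sec:small}, the space $U^\new(M)$ has dimension $9$, $24$, $45$, $75$ for $M=2,3,4,6$, and is zero for all other $M$. So (1) follows from \eqref{eq:new} and Proposition \ref{prop:H1}, and $U(N)=U(N_0)$.

The inclusion in (2) is therefore an isomorphism on $H_1(-;\Q)$. It is surjective on $H_2(-;\Q)$, because the index is finite. By Stallings' theorem \cite{St}, a morphism with these two properties induces an isomorphism of Malcev Lie algebras. Formality holds for $N\geq3$ by Proposition \ref{prop:H1}. For $N=1,2$ it follows by comparison with the level $5N$.

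Finally, the congruence subgroup property of $\Sp_4(\Z)$ \cite{BMS} shows that $G$ contains some $\Mod_2(N)$, and we may assume that $12\mid N$. Then $H^1(G;\Q)=U(N)^G=U(12)^G$.
\end{proof}

\end{document}
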